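\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}

\title[Fluctuations with unknown equilibrium states]{Non-equilibrium and stationary fluctuations of boundary driven lattice gases with unknown equilibrium states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study one-dimensional attractive lattice gases of gradient type, with at most $K$ particles per site, in contact with reservoirs slowed by a factor $n^{-\theta}$, $0\le\theta\le1$. The bulk rates need not satisfy detailed balance, have an explicit invariant measure, or be close to those of a solvable model. We prove that the non-equilibrium density fluctuations converge to the Ornstein--Uhlenbeck process of fluctuating hydrodynamics, and that the stationary fluctuations are Gaussian, with the predicted long range covariance.
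\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Fluctuating hydrodynamics predicts that the density of a diffusive system deviates from its hydrodynamic profile by a Gaussian field. This field should be determined by the diffusion coefficient and by the strength of the noise in the current. The prediction covers steady states driven by reservoirs, where it leads to long range correlations \cite{spohn}. It does not ask that the dynamics be reversible, or that its equilibrium states be known.

The existing proofs do ask for such information. The first ones concern models with duality or special structure \cite{fpv,ravi}, and the Ginzburg--Landau model \cite{cy}. Relative entropy with respect to a product measure has since been used to treat the weakly asymmetric exclusion process \cite{jm} and gradient exclusion processes with speed change \cite{ls}, on tori of dimension at most three. With reservoirs, the symmetric simple exclusion process was analyzed in \cite{lmo}, then by Franco, Gon\c calves and Neumann \cite{fgn} for slowed boundaries, and then in \cite{gjmn} for all boundary speeds. These three works use a closed equation for the two-point correlations. Recent extensions cover nonlinear reservoirs \cite{bgt}, the zero-range process \cite{gnr} and an exclusion process carrying energy \cite{dacunha}. In all the works just cited, local equilibrium is described by explicit product measures. For systems with unknown invariant measures there are laws of large numbers, such as the Euler limits of \cite{sep,bgrs} and the homogenization theorem of \cite{cds}.

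In this article we prove the fluctuation theorems for a class of interacting particle systems whose equilibrium states are not known. The class consists of the symmetric nearest neighbor misanthrope processes \cite{coc} with bounded occupation numbers and gradient current, without the algebraic conditions that make a product measure invariant. The hydrodynamic equation is in general nonlinear, the correlation equations do not close, and no parameter is assumed to be small. We obtain the non-equilibrium fluctuations under the hypothesis on the initial correlations used in \cite{fgn}, with no regularity of the initial profile. We also obtain the stationary fluctuations for arbitrary reservoir parameters. Both Dirichlet and Robin boundary conditions are covered.

The proof uses no reference measure and no Boltzmann--Gibbs principle. We write the fluctuation at time $t$ as the terminal value of its Doob martingale. A jump of this martingale is the effect, on the expected future density, of displacing one particle by one site. We compute this effect to leading order, uniformly over all configurations near the hydrodynamic profile. The displacement creates two second class particles, and by the gradient condition their distance is a martingale. This remains true at the boundary if a reservoir of speed $n^{-\theta}$ is regarded as an absorbing point at distance $n^\theta$. The problem is thereby reduced to the motion of one second class particle. To show that it sees typical environments, we run two copies of it in the same environment and bound the time they spend together. This is done for particles and for holes, because either estimate alone degenerates on part of the state space.

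Several ingredients have a history. Representing a variance through a linearized dynamics, and homogenizing the latter, is the approach of \cite{ns} to gradient fields. The area between ordered interfaces is the basic quantity in \cite{wilson}, and the passage from Lipschitz contraction to concentration is as in \cite{oll}. The use of an $L^p$ bound on the environment seen from a balanced walk goes back to \cite{pv,lawler}. A second class particle out of equilibrium was studied in \cite{jls} for a zero-range process with product measures. The classification of equilibria by coupling follows \cite[Chapter VIII]{liggett}, and the quadratic identity of Section \ref{s8} is a variant of the $H^{-1}$ method of \cite{cy,fs}.

Our argument needs dimension one, attractiveness and the gradient condition. We do not treat non-gradient systems with unknown equilibria, for which a second class particle is no longer a martingale.

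The article is organized as follows. Section \ref{s2} contains the model and the results, the main ones being Theorems \ref{thm:noneq} and \ref{thm:stat}. Section \ref{s3} collects the facts about the macroscopic and microscopic semigroups from which these theorems are deduced in Sections \ref{s4} and \ref{s5}. Tightness is proved in Section \ref{s6}. Sections \ref{s7}, \ref{s8} and \ref{s9} contain the estimates on second class particles, the local equilibrium and the linear response. They do not use Sections \ref{s4}--\ref{s6}.

\section{Statement of results}\label{s2}

\subsection{The model}
Fix an integer $K\ge1$ and a function $b:\{0,\dots,K\}^2\to[0,\infty)$. A particle jumps from a site holding $a$ particles to a given neighboring site holding $c$ particles at rate $b(a,c)$. We assume:
\begin{itemize}
\item[(H1)] $b(a,c)>0$ if and only if $a\ge1$ and $c\le K-1$;
\item[(H2)] $b(a,c)$ is non-decreasing in $a$ and non-increasing in $c$;
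\item[(H3)] $b(a,c)-b(c,a)=A(a)-A(c)$ for a strictly increasing function $A$.
\end{itemize}
We normalize $A(0)=0$ and $A(K)=1$, and we set
\[
d(a)=A(a+1)-A(a)\quad(0\le a<K),\qquad d_*=\min_a d(a)>0 .
\]

Let $\Sigma_n=\{1,\dots,n-1\}$ with $n\ge4$, let $\Omega_n=\{0,\dots,K\}^{\Sigma_n}$, and let $\delta_x$ be the configuration with one particle at $x$. Fix $\alpha,\beta\in(0,1)$ and $\theta\in[0,1]$. Put $L=n^\theta$, $r_1=\alpha$ and $r_{n-1}=\beta$. The process $\{\eta_t:t\ge0\}$ has generator $\mc L_n=\mc L_{n,o}+\mc L_{n,b}$, where
\begin{align*}
\mc L_{n,o}G(\eta)&=\sum_{\substack{x,y\in\Sigma_n\\|x-y|=1}}b(\eta(x),\eta(y))\big[G(\eta-\delta_x+\delta_y)-G(\eta)\big],\\
\mc L_{n,b}G(\eta)&=\frac1L\sum_{x\in\{1,n-1\}}\Big\{r_x\big(1-A(\eta(x))\big)\big[G(\eta+\delta_x)-G(\eta)\big]\\
&\hspace{30mm}+(1-r_x)A(\eta(x))\big[G(\eta-\delta_x)-G(\eta)\big]\Big\}.
\end{align*}
It is irreducible, and $\mu_{ss}$ denotes its stationary measure. For $K=1$ and $\theta=1$ this is the model of \cite{fgn}.

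\begin{remark}\rm
For every strictly increasing $A$ with $A(0)=0$ and $A(K)=1$, and every $\lambda\in[0,1]$, the rates
\[
b(a,c)=\lambda\min\{A(a),1-A(c)\}+(1-\lambda)A(a)(1-A(c))
\]
satisfy (H1)--(H3). Take $K=3$, $A(a)=a/3$ and $\lambda=1$. On three consecutive sites, the product of the rates along the cycle $310\to220\to211\to301\to310$ is $4/3^4$, and along the reversed cycle it is $3/3^4$. So the bulk dynamics is not reversible. Nor does it preserve, on rings, a homogeneous product measure with full support. Indeed, testing invariance on configurations of period two would show that each bond preserves the measure, and a single bond performs a birth and death chain, so detailed balance would hold.
\end{remark}

\subsection{Hydrodynamic limit}
Let $\tau_x$ denote the shifts. Let $\mc M$ be the set of translation invariant probability measures on $\{0,\dots,K\}^{\bb Z}$ that are stationary for the bulk dynamics on $\bb Z$. The \emph{density} of a configuration is the limit of its averages over $[-m,m]$.

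\begin{proposition}[Equilibrium states]\label{prop:eq}
For each $r\in[0,K]$ there is exactly one $\nu_r\in\mc M$ under which the density is almost surely $r$. It is ergodic under translations, it depends continuously on $r$, and every element of $\mc M$ is a mixture of the $\nu_r$. The function $\Phi(r)=\nu_r[A(\eta(0))]$ is of class $C^1$, and $D=\Phi'$ satisfies $d_*\le D\le1$.
\end{proposition}

The strength of the noise is the mean jump rate across a bond,
\[
\sigma(r)=\nu_r\big[b(\eta(0),\eta(1))+b(\eta(1),\eta(0))\big].
\]
In general we have no formula for $\nu_r$, $\Phi$ or $\sigma$.

Let $\ell=1$ if $\theta=1$ and $\ell=0$ if $\theta<1$. The hydrodynamic equation is
\begin{equation}\label{hydro}
\begin{cases}
\p_t\rho=\p_u^2\Phi(\rho), & u\in(0,1),\\
\Phi(\rho)-\ell\,\p_u\Phi(\rho)=\alpha, & u=0,\\
\Phi(\rho)+\ell\,\p_u\Phi(\rho)=\beta, & u=1,\\
\rho(0,\cdot)=\rho_0 .
\end{cases}
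\end{equation}
Let $\mc C$ be the space of smooth functions $\phi$ on $[0,1]$ such that
\begin{equation}\label{bc}
\phi(0)=\ell\,\phi'(0),\qquad \phi(1)=-\ell\,\phi'(1).
\end{equation}
Write $\rho_t=\rho(t,\cdot)$. A \emph{weak solution} of \eqref{hydro} is a measurable function with values in $[0,K]$ such that, for all $t$ and all $\phi\in\mc C$,
\begin{equation}\label{weak}
\int_0^1(\rho_t-\rho_0)\phi\,du=\int_0^t\Big\{\int_0^1\Phi(\rho_s)\phi''\,du+\alpha\phi'(0)-\beta\phi'(1)\Big\}\,ds .
\end{equation}
For $f:[0,1]\to\bb R$ put $G_f(\eta)=\sum_{x\in\Sigma_n}f(\frac xn)\eta(x)$. We write $\eta^n\to\rho_0$ if $n^{-1}G_f(\eta^n)\to\int f\rho_0$ for every continuous $f$. Throughout, $T>0$ is fixed.

\begin{theorem}[Hydrodynamic limit]\label{thm:hydro}
Let $\rho_0:[0,1]\to[0,K]$ be measurable. Equation \eqref{hydro} has a unique weak solution. If the initial configurations converge to $\rho_0$ in probability, then $\eta_{tn^2}\to\rho_t$ in probability for each $t$. If $\theta=1$, the functions $\eps^{-1}\int_0^\eps\Phi(\rho(\cdot,u))du$ and $\eps^{-1}\int_{1-\eps}^1\Phi(\rho(\cdot,u))du$ have weak-$*$ limits $m_0$ and $m_1$ in $L^\infty(0,T)$ as $\eps\to0$.
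\end{theorem}

\subsection{Density fluctuations}

\subsubsection{The space of test functions}
Let $\mc S=\mc C$ if $\theta=1$, and $\mc S=C_c^\infty(0,1)$ if $\theta<1$. For $f\in\mc S$ and $s\le t$, let $T_{s,t}f=U(s,\cdot)$, where $U$ solves
\begin{equation}\label{back}
\p_sU+D(\rho(s,u))\,\p_u^2U=0,\qquad U(t,\cdot)=f,
\end{equation}
with the boundary conditions \eqref{bc}. See Proposition \ref{prop:back} for the precise meaning. Define
\begin{equation}\label{form}
\begin{split}
\<f,g\>_s={}&\int_0^1\sigma(\rho(s,u))f'(u)g'(u)\,du+\ell\big[\alpha+(1-2\alpha)m_0(s)\big]f(0)g(0)\\
&+\ell\big[\beta+(1-2\beta)m_1(s)\big]f(1)g(1),
\end{split}
\end{equation}
where the last two terms are absent if $\ell=0$.

\subsubsection{The density fluctuation field}
Given an initial measure $\mu_n$ on $\Omega_n$, set
\[
\Y^n_t(f)=\frac1{\sqrt n}\sum_{x\in\Sigma_n}f(\tfrac xn)\Big(\eta_{tn^2}(x)-\bb E_{\mu_n}[\eta_{tn^2}(x)]\Big).
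\]

\subsubsection{Non-equilibrium fluctuations}
We make three assumptions on $\mu_n$.

\begin{assumption}\label{a1}
Under $\mu_n$, the configuration converges in probability to a measurable profile $\rho_0:[0,1]\to[0,K]$.
\end{assumption}

\begin{assumption}\label{a2}
There is a constant $C$ such that $|\mathrm{Cov}_{\mu_n}(\eta(x),\eta(y))|\le C/n$ for all $n$ and all $x\ne y$.
\end{assumption}

\begin{assumption}\label{a3}
The finite-dimensional distributions of $\{\Y^n_0(g):g\in C[0,1]\}$ converge to those of a field $\Y_0$.
\end{assumption}

They hold for product measures with continuously varying marginals, and for any deterministic sequence $\eta^n\to\rho_0$.

\begin{theorem}[Non-equilibrium fluctuations]\label{thm:noneq}
Under Assumptions \ref{a1}--\ref{a3}, for all $f_1,\dots,f_k\in\mc S$ the process $(\Y^n_\cdot(f_i))_{i\le k}$ converges in law in $\mc D([0,T],\bb R^k)$ to $(\Y_\cdot(f_i))_{i\le k}$, where
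\begin{equation}\label{mild}
\Y_t(f)=\Y_0(T_{0,t}f)+W_t(f).
\end{equation}
Here $W$ is a centered Gaussian field, independent of $\Y_0$, with covariance
\begin{equation}\label{cov}
E[W_t(f)W_{t'}(g)]=\int_0^{t\wedge t'}\<T_{s,t}f,T_{s,t'}g\>_s\,ds .
\end{equation}
\end{theorem}

Formula \eqref{mild} is the mild form of the equation
\[
\p_t\Y=\p_u^2\big(D(\rho)\Y\big)+\p_u\big(\sqrt{\sigma(\rho)}\,\dot{\mc W}\big),
\]
where $\dot{\mc W}$ is a space-time white noise. When $\theta=1$ there is an additional noise at each end point.

\subsubsection{Stationary fluctuations}
The profile $\bar\rho$ defined by
\[
\Phi(\bar\rho(u))=\alpha+(\beta-\alpha)\frac{u+\ell}{1+2\ell}
\]
is a stationary solution of \eqref{hydro}. For this solution we write $T_t=T_{0,t}$, and we denote the form \eqref{form} by $\<\cdot,\cdot\>_{ss}$.

\begin{theorem}[Stationary fluctuations]\label{thm:stat}
Let $\mu_n=\mu_{ss}$. Then the configuration converges to $\bar\rho$ in probability. The finite-dimensional distributions of $\{\Y^n_0(f):f\in\mc S\}$ converge to those of the centered Gaussian field with covariance
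\begin{equation}\label{statcov}
\int_0^\infty\<T_tf,T_tg\>_{ss}\,dt=\int_0^1\chi(\bar\rho)fg\,du+\int_0^\infty\mc B(T_tf\cdot T_tg)\,dt .
\end{equation}
Here $\chi=\sigma/(2D)$ and
\begin{align*}
\mc B(\phi)=\frac12\int_0^1\sigma(\bar\rho)\phi''\,du&+\ell\big[\alpha+(1-2\alpha)\Phi(\bar\rho(0))\big]\phi(0)\\
&+\ell\big[\beta+(1-2\beta)\Phi(\bar\rho(1))\big]\phi(1).
\end{align*}
\end{theorem}

The first term on the right of \eqref{statcov} is a white noise. Its variance obeys the Einstein relation $\sigma=2D\chi$, although detailed balance may fail. The second term carries the long range correlations. If $\alpha=\beta=\Phi(r)$, it equals
\[
\ell\,\big[2\alpha(1-\alpha)-\sigma(r)\big]\int_0^\infty\big\{T_tf(0)T_tg(0)+T_tf(1)T_tg(1)\big\}\,dt .
\]
Thus, for $\theta=1$, equal reservoirs produce long range correlations unless the bulk and boundary noises have the same strength, as they do for simple exclusion.

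\section{Semigroup results}\label{s3}

Constants $C$ and $c>0$ do not depend on $n$. They may depend on $T$ and on the test functions, unless stated otherwise.

\subsection{The backward equation}
Let $\mc H=H^1(0,1)$ if $\ell=1$ and $\mc H=H^1_0(0,1)$ if $\ell=0$, with
\[
\|f\|_{\mc H}^2=\int_0^1(f')^2\,du+\ell\big(f(0)^2+f(1)^2\big).
\]
Let $\bb W$ be the space of functions $U$ on $[0,t]\times[0,1]$ such that $U$, $\p_sU$ and $\p_u^2U$ are square integrable and \eqref{bc} holds for almost every $s$. Expanding in the eigenfunctions of $\p_u^2$ with the conditions \eqref{bc}, one sees that $\bb W$ embeds continuously in $C([0,t],\mc H)$ and that its smooth elements are dense.

\begin{proposition}\label{prop:back}
For $f\in\mc H$, equation \eqref{back} has a unique solution $U\in\bb W$. The derivative $\p_uU$ is continuous on $[0,t)\times(0,1)$. Moreover, $\|T_{s,t}f\|_{\mc H}\le e^{-c(t-s)}\|f\|_{\mc H}$.
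\end{proposition}

\begin{proof}
Let $a$ be measurable with $d_*\le a\le1$. If $U\in\bb W$ and $\p_sU+a\p_u^2U=g$, then
\[
\frac12\frac{d}{ds}\|U\|_{\mc H}^2=\int_0^1a(\p_u^2U)^2\,du-\int_0^1g\,\p_u^2U\,du .
\]
This bounds $\|U\|_{\bb W}$ by $C(\|U(t,\cdot)\|_{\mc H}+\|g\|_{L^2})$. Existence and uniqueness follow by the method of continuity, starting from $a\equiv1$. The decay follows from the same identity, since $\|U\|_{\mc H}\le C\|\p_u^2U\|_{L^2}$.

Finally, $V=\p_uU$ is a weak solution of $\p_sV+\p_u(D(\rho)\p_uV)=0$. By the De Giorgi--Nash--Moser theorem, weak solutions of uniformly parabolic equations in divergence form with bounded measurable coefficients are H\"older continuous away from the parabolic boundary \cite[Chapter III]{lsu}.
\end{proof}

\subsection{The microscopic semigroup}
Let $P_t=e^{tn^2\mc L_n}$. We represent the reservoirs by the two points
\[
o_-=1-L,\qquad o_+=n-1+L .
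\]
Set $\bar\Sigma_n=\Sigma_n\cup\{o_-,o_+\}$ and $\delta_{o_\pm}=0$. A point $y\in\bar\Sigma_n$ is \emph{free} for $\zeta\in\Omega_n$ if $y=o_\pm$ or $\zeta(y)<K$. For $G:\Omega_n\to\bb R$ define
\[
\|G\|=n\,\max\Big\{\frac{|G(\zeta+\delta_z)-G(\zeta+\delta_y)|}{z-y}:\ \zeta\in\Omega_n,\ y<z\text{ free for }\zeta\Big\}.
\]
The next two propositions are proved in Sections \ref{s7} and \ref{s9}.

\begin{proposition}\label{prop:lip}
The following bounds hold for all $t\ge0$, with constants independent of $t$ and $G$.
\begin{itemize}
\item[(a)] $\|P_tG\|\le\min\{1,Ce^{-ct}\}\|G\|$.
\item[(b)] If $f\in\mc S$, then $\|G_f\|\le C$ and $\|P_tG_f-G_f\|\le C(\sqrt t+1/n)$.
\item[(c)] For every $\eta\in\Omega_n$,
\begin{align*}
\bb E_\eta\big[(G(\eta_{tn^2})-P_tG(\eta))^2\big]&\le Cn\|G\|^2,\\
\bb E_\eta\big[(G(\eta_{tn^2})-P_tG(\eta))^4\big]&\le C(n^2t^2+nt)\|G\|^4 .
\end{align*}
In particular, $\mathrm{Var}_{\mu_{ss}}(G)\le Cn\|G\|^2$.
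\end{itemize}
\end{proposition}

Given $f\in\mc S$ and $s<t$, the \emph{response} to an extra particle at a free point $y$ is
\[
R^n_s(y,\zeta)=P_{t-s}G_f(\zeta+\delta_y)-P_{t-s}G_f(\zeta).
\]
It vanishes at $o_\pm$. By Proposition \ref{prop:lip},
\begin{equation}\label{Rlip}
|R^n_s(z,\zeta)-R^n_s(y,\zeta)|\le C|z-y|/n .
\end{equation}

\begin{proposition}[Linear response]\label{prop:resp}
Let $\rho$ solve \eqref{hydro}, and fix $f\in\mc S$ and $0\le s<t\le T$. Suppose that $\zeta^n\to\rho_s$, that $y_n\in\Sigma_n$ is free for $\zeta^n$, and that $y_n/n\to u\in[0,1]$.
\begin{itemize}
\item[(a)] $R^n_s(y_n,\zeta^n)\to T_{s,t}f(u)$. Also, $|\p_uT_{s,t}f|\le C$ uniformly in $s$.
\item[(b)] If $u\in(0,1)$ and $y_n+1$ is also free for $\zeta^n$, then
\[
n\big[R^n_s(y_n+1,\zeta^n)-R^n_s(y_n,\zeta^n)\big]\to\p_uT_{s,t}f(u).
\]
\end{itemize}
\end{proposition}

Since the sequences are arbitrary, the convergence is uniform in the site (away from the boundary in (b)) and over any families of configurations converging uniformly to $\rho_s$.

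We also need local equilibrium, which is proved in Section \ref{s8}. Whenever shifts are applied, configurations in $\Omega_n$ are extended by zero to $\bb Z$.

\begin{proposition}[Local equilibrium]\label{prop:loc}
Start from deterministic configurations converging to $\rho_0$.
\begin{itemize}
\item[(a)] The measures $ds\,\frac1n\sum_{x\in\Sigma_n}\delta_{x/n}(du)\,\bb P(\tau_x\eta_{sn^2}\in d\eta)$ converge weakly to $ds\,du\,\nu_{\rho(s,u)}(d\eta)$.
\item[(b)] For $g$ local and $\psi$ bounded and continuous on $(0,T)\times(0,1)$,
\[
\int_0^T\frac1n\sum_{x}\psi(s,\tfrac xn)g(\tau_x\eta_{sn^2})\,ds\longrightarrow\int_0^T\!\!\int_0^1\psi\,\nu_{\rho(s,u)}[g]\,du\,ds\quad\text{in }L^1 .
\]
\item[(c)] If $\theta=1$ and $\psi\in L^\infty(0,T)$, then $\int_0^T\psi(s)A(\eta_{sn^2}(1))\,ds\to\int_0^T\psi m_0\,ds$ in $L^1$. The same holds at $n-1$, with $m_1$.
\end{itemize}
\end{proposition}

\section{Proof of Theorem \ref{thm:noneq}}\label{s4}

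We identify the finite-dimensional distributions here and leave tightness to Section \ref{s6}. Decompose $\Y^n_t(f)=Z^n_t(f)+W^n_t(f)$, where
\begin{align*}
Z^n_t(f)&=n^{-1/2}\big(P_tG_f(\eta_0)-\mu_n[P_tG_f]\big),\\
W^n_t(f)&=n^{-1/2}\big(G_f(\eta_{tn^2})-P_tG_f(\eta_0)\big).
\end{align*}

\subsection{Martingale decomposition}

\begin{lemma}\label{lem:W}
Under Assumption \ref{a1}, the finite-dimensional distributions of $W^n$, conditionally on $\eta_0$, converge in probability to those of $W$.
\end{lemma}

\begin{proof}
It suffices to treat deterministic initial configurations converging to $\rho_0$. Fix times $t_1,\dots,t_k$ and functions $f_1,\dots,f_k\in\mc S$. Let $M^n_s$ be the conditional expectation of $\sum_iW^n_{t_i}(f_i)$ given the process up to time $sn^2$. Let $R_s$ be the sum of the responses associated with the pairs $(t_i,f_i)$ for which $t_i>s$, and put
\[
F_s=\sum_{i:\,t_i>s}T_{s,t_i}f_i .
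\]
By \eqref{Rlip}, the jumps of the martingale $M^n$ are at most $Cn^{-1/2}$. Writing $\eta=\eta_{sn^2}$, the time derivative of its predictable quadratic variation is
\begin{equation}\label{qv}
\begin{split}
&\frac1n\sum_{|x-y|=1}b(\eta(x),\eta(y))\Big(n\big[R_s(y,\eta-\delta_x)-R_s(x,\eta-\delta_x)\big]\Big)^2\\
&+\frac nL\sum_{x\in\{1,n-1\}}\Big\{r_x\big(1-A(\eta(x))\big)R_s(x,\eta)^2+(1-r_x)A(\eta(x))R_s(x,\eta-\delta_x)^2\Big\}.
\end{split}
\end{equation}

Each term of the first sum is bounded, by \eqref{Rlip}. For fixed $s$, the configuration $\eta_{sn^2}$ converges to $\rho_s$ in probability. Proposition \ref{prop:resp}(b) and dominated convergence therefore allow us to replace the square in the first line by $(\p_uF_s(x/n))^2$, with an error that vanishes in $L^1(ds\otimes\bb P)$. We apply Proposition \ref{prop:loc}(b) between consecutive times $t_i$. The time integral of the first line then converges to that of $\int\sigma(\rho_s)(\p_uF_s)^2du$.

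By \eqref{Rlip}, $|R_s|\le CL/n$ at the sites $1$ and $n-1$. So the second line is $O(L/n)$, which is negligible if $\theta<1$. If $\theta=1$, Proposition \ref{prop:resp}(a) lets us replace $R_s$ at these sites by $F_s(0)$ and $F_s(1)$. Since
\[
\alpha(1-A)+(1-\alpha)A=\alpha+(1-2\alpha)A,
\]
Proposition \ref{prop:loc}(c) yields the boundary terms of \eqref{form}.

Hence $\<M^n\>_t\to\int_0^t\<F_s,F_s\>_s\,ds$ in probability for every $t$. Martingales with uniformly vanishing jumps, whose predictable quadratic variations converge in probability to a deterministic continuous function, converge to the Gaussian martingale with that variance \cite[Chapter VIII]{js}. This gives \eqref{cov}.
\end{proof}

\subsection{The initial condition}
The \emph{height function} of $\eta$ is $h(x)=\sum_{z\le x}\eta(z)$, $0\le x\le n-1$. For $x\le n-2$, a unit change of $h(x)$ moves one particle between $x$ and $x+1$. A unit change of $h(n-1)$ adds or removes a particle at $n-1$.

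\begin{lemma}\label{lem:path}
Let $\eta,\eta'\in\Omega_n$ have height functions $h,h'$. They are joined by a path in $\Omega_n$ that makes exactly $|h(x)-h'(x)|$ unit changes at each $x$, and whose height functions stay between $h\wedge h'$ and $h\vee h'$.
\end{lemma}

\begin{proof}
Passing through $h\vee h'$, we may assume that $h\le h'$ and $h\ne h'$. Among the sites where $h<h'$, choose $x$ minimizing $h(x)-Kx/2$. If $\eta(x)=K$, then $x-1$ would be such a site with a smaller value. If $x\le n-2$ and $\eta(x+1)=0$, the same would be true of $x+1$. So $h(x)$ can be raised by one, and we iterate.
\end{proof}

Consequently,
\begin{equation}\label{dist}
|G(\eta)-G(\eta')|\le\frac{\|G\|}{n}\,\mathrm{dist}(\eta,\eta'),
\end{equation}
where $\mathrm{dist}(\eta,\eta')=\sum_{x\le n-2}|h(x)-h'(x)|+L|h(n-1)-h'(n-1)|$.

Now fix $t>0$ and $f\in\mc S$. Put $F=T_{0,t}f$ and $\Gamma=P_tG_f-G_F$. Let $\eta,\eta'$ be independent with law $\mu_n$. By Assumption \ref{a2}, $E(h(x)-h'(x))^2\le Cn$ for every $x$. By Assumption \ref{a1}, all the configurations on the path of Lemma \ref{lem:path} converge to $\rho_0$, uniformly and in probability.

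Fix $\eps>0$. Proposition \ref{prop:resp}, with $s=0$, bounds the change of $\Gamma$ in one step of the path as follows:
\begin{itemize}
\item by $\omega_n/n$ if $\eps n\le x\le(1-\eps)n$;
\item by $C/n$ for the other sites $x\le n-2$;
\item by $\omega_n$ if $x=n-1$.
\end{itemize}
Here $\omega_n$ is a bounded random variable that tends to zero in probability. By the Cauchy--Schwarz inequality, $E|\Gamma(\eta)-\Gamma(\eta')|\le(C\eps+o(1))\sqrt n$. Therefore
\[
Z^n_t(f)-\Y^n_0(T_{0,t}f)\longrightarrow0\quad\text{in }L^1 .
\]
Together with Lemma \ref{lem:W} and Assumption \ref{a3}, this proves convergence of the finite-dimensional distributions to those of \eqref{mild}, with $W$ independent of $\Y_0$. \qed

\section{Proof of Theorem \ref{thm:stat}}\label{s5}

Let $f\in\mc S$. Since $\mathrm{dist}\le Cn^2$, Proposition \ref{prop:lip} and \eqref{dist} give
\[
\big|\mu_{ss}[G_f]-P_tG_f(\eta)\big|\le Cne^{-ct}\qquad\text{for all }\eta\in\Omega_n .
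\]
Choose $\eta=\eta^n\to\bar\rho$. By Theorem \ref{thm:hydro}, $n^{-1}P_tG_f(\eta^n)\to\int f\bar\rho$ for each $t$. Letting $t\to\infty$, we get $n^{-1}\mu_{ss}[G_f]\to\int f\bar\rho$. As $\mathrm{Var}_{\mu_{ss}}(G_f)\le Cn$, the measures $\mu_{ss}$ satisfy Assumption \ref{a1} with the profile $\bar\rho$.

By stationarity, $\Y^n_0(f)$ has the law of $Z^n_t(f)+W^n_t(f)$ for every $t$. By Proposition \ref{prop:lip},
\[
\bb E\big[Z^n_t(f)^2\big]\le C\|P_tG_f\|^2\le Ce^{-2ct},
\]
with constants independent of $t$. By Lemma \ref{lem:W}, $W^n_t(f)$ converges to a centered Gaussian variable with variance $\int_0^t\<T_sf,T_sf\>_{ss}\,ds$. This integral converges as $t\to\infty$, by Proposition \ref{prop:back}. Letting $n\to\infty$ and then $t\to\infty$, and using linearity in $f$, we obtain a Gaussian limit whose covariance is the left side of \eqref{statcov}.

Finally, let $F=T_tf$ and $H=T_tg$. Since $\chi D=\sigma/2$,
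\[
\frac d{dt}\int_0^1\chi(\bar\rho)FH\,du=\frac12\int_0^1\sigma(\bar\rho)(FH)''\,du-\int_0^1\sigma(\bar\rho)F'H'\,du .
\]
Integration over $t\in(0,\infty)$ gives the right side of \eqref{statcov}. \qed

\section{Tightness}\label{s6}

Fix $f\in\mc S$, and write $G=G_f$, $Z^n_t=Z^n_t(f)$ and $W^n_t=W^n_t(f)$. We show that $Z^n$ and $W^n$ are tight with continuous limit points. This implies joint tightness for several test functions.

By Assumption \ref{a2}, $Z^n_0$ is bounded in $L^2$. By Proposition \ref{prop:lip}, for $s<t$,
\[
\|P_tG-P_sG\|\le\|P_{t-s}G-G\|\le C(\sqrt{t-s}+1/n).
\]
So \eqref{dist} yields
\[
|Z^n_t-Z^n_s|\le C(\sqrt{t-s}+1/n)\,\Xi_n,\qquad\Xi_n=n^{-3/2}\int\mathrm{dist}(\eta_0,\eta')\,\mu_n(d\eta').
\]
Assumption \ref{a2} gives $\bb E[\Xi_n]\le C$, which settles the case of $Z^n$.

For $W^n$, put $H=P_{t-s}G-G$. Then
\[
\sqrt n\,(W^n_t-W^n_s)=\big[G(\eta_{tn^2})-P_{t-s}G(\eta_{sn^2})\big]+\big[H(\eta_{sn^2})-P_sH(\eta_0)\big].
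\]
By Proposition \ref{prop:lip}(b) and (c),
\begin{equation}\label{four}
\bb E(W^n_t-W^n_s)^4\le C(t-s)^2\qquad\text{if }t-s\ge1/n .
\end{equation}
Write $W^n=N^n+I^n$, where $N^n$ is the Dynkin martingale of $n^{-1/2}G(\eta_{tn^2})$. Its jumps are $O(n^{-1/2})$ and its predictable quadratic variation grows at a bounded rate. Hence $N^n$ is tight with continuous limit points, and it also satisfies \eqref{four}.

By (H3) and summation by parts, $|n^2\mc L_nG|\le Cn$. Thus $I^n$ is Lipschitz with constant $C\sqrt n$. It follows that $\bb E(I^n_t-I^n_s)^4\le C(t-s)^2$ both for $t-s\le1/n$ and for $t-s\ge1/n$. Kolmogorov's criterion concludes the proof. \qed

\section{Second class particles}\label{s7}

\subsection{Construction}
Let $\zeta_t$ have generator $\mc L_n$. We add a particle $X_t\in\bar\Sigma_n$, started at a point that is free for $\zeta_0$. Suppose that $X=y\in\Sigma_n$ and $\zeta(y)=a$. For each neighbor $z\in\Sigma_n$ of $y$, with $\zeta(z)=c$, the rules are:
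\begin{itemize}
\item[(i)] $X$ jumps alone to $z$ at rate $b(a+1,c)-b(a,c)$;
\item[(ii)] when a particle of $\zeta$ jumps from $z$ to $y$, then $X$ moves to $z$ at the same instant with probability $1-b(c,a+1)/b(c,a)$.
\end{itemize}
If $y=1$, then $X$ also jumps alone to $o_-$ at rate $(1-\alpha)d(a)/L$. Moreover, when a particle of $\zeta$ is created at $1$, it moves to $o_-$ with probability $d(a)/(1-A(a))$. The rules at $n-1$ are analogous, and the points $o_\pm$ are absorbing.

This is the basic coupling, so $\zeta_t+\delta_{X_t}$ also has generator $\mc L_n$. By (H3), the total rate of a jump of $X$ from $y$ to $z$ is
\[
b(a+1,c)-b(a,c)+b(c,a)-b(c,a+1)=d(a).
\]
The total rate of a jump from an end site to the adjacent reservoir is $d(a)/L$. Therefore, for $\phi:\bar\Sigma_n\to\bb R$,
\begin{equation}\label{dyn}
\phi(X_t)-\int_0^td(\zeta_s(X_s))\,\Delta\phi(X_s)\,ds\quad\text{is a martingale.}
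\end{equation}
Here $\Delta$ is the usual second difference on $\{2,\dots,n-2\}$. At the left end,
\[
\Delta\phi(1)=\phi(2)-\phi(1)+\frac{\phi(o_-)-\phi(1)}L,
\]
and the definition at $n-1$ is symmetric. The integrand is zero at $o_\pm$. Affine functions satisfy $\Delta\phi=0$, so \emph{$X$ is a martingale}.

Two such particles can be run over the same $\zeta$, independently given its trajectory. They never jump simultaneously from different sites, because rule (ii) concerns only the site where the particle of $\zeta$ arrives.

Start them at free points $y<z$, call them $X^-$ and $X^+$, and keep them together once they meet. Their distance $J=X^+-X^-$ is then a non-negative martingale. Let $\varsigma$ be the first time at which they have met or are both absorbed. For every $G$,
\begin{equation}\label{rep}
P_tG(\zeta+\delta_z)-P_tG(\zeta+\delta_y)=\bb E\big[G(\zeta_{tn^2}+\delta_{X^+_{tn^2}})-G(\zeta_{tn^2}+\delta_{X^-_{tn^2}})\big],
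\end{equation}
and the integrand vanishes on $\{\varsigma\le tn^2\}$.

\begin{lemma}\label{lem:pair}
For all $t>0$,
\[
\bb E[\varsigma\wedge t]\le C(z-y)\sqrt t,\qquad \bb P(\varsigma>t)\le C(z-y)/\sqrt t .
\]
Consequently, for every $\phi:\bar\Sigma_n\to\bb R$,
\begin{equation}\label{pairphi}
\Big|\bb E\big[\phi(X^+_t)-\phi(X^-_t)\big]-\big(\phi(z)-\phi(y)\big)\Big|\le C\|\Delta\phi\|_\infty(z-y)\sqrt t .
\end{equation}
\end{lemma}

\begin{proof}
Let $m=1+\sqrt t$ and $g(j)=m^2-((m-j)^+)^2$. This function is concave, and $0\le g(j)\le2mj$ for $j\ge0$. Since $J$ is a martingale, $g(J)$ has non-positive drift. Before $\varsigma$, the process $J$ makes unit jumps at rate at least $d_*$. So the drift is at most $-d_*$ while $J\le m-1$, and
\[
d_*\,\bb E\int_0^\varsigma\one\{J_s\le\sqrt t\}\,ds\le2m(z-y).
\]
Also, $\bb P(J_s>\sqrt t)\le(z-y)/\sqrt t$ for each $s$. These two bounds give the first claim for $t\ge1$, and for $t<1$ it is trivial because $z-y\ge1$. The second claim follows by Markov's inequality. Estimate \eqref{pairphi} follows from \eqref{dyn}, since the two drifts cancel after $\varsigma$.
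\end{proof}

\subsection{Proof of Proposition \ref{prop:lip}}
(a) The right side of \eqref{rep} is bounded in absolute value by
\[
\|G\|\,\bb E[J_{tn^2}]/n=\|G\|(z-y)/n .
\]
It is also bounded by $3\|G\|\,\bb P(\varsigma>tn^2)$, since $J\le3n$. By Lemma \ref{lem:pair}, $\bb P(\varsigma>n^2)\le C(z-y)/n$. The same lemma provides a constant $t_0$ such that $\bb P(\varsigma>t_0n^2)\le1/2$ from every starting state. The Markov property then gives $\bb P(\varsigma>tn^2)\le Ce^{-ct}(z-y)/n$ for $t\ge1$.

(b) Let $\phi_0$ equal $f(\cdot/n)$ on $\Sigma_n$ and zero at $o_\pm$. Then $G_f(\zeta+\delta_y)-G_f(\zeta)=\phi_0(y)$. For $f\in\mc S$, the function $\phi_0$ has Lipschitz constant at most $C/n$, so $\|G_f\|\le C$.

Let $\phi$ agree with $\phi_0$ on $\Sigma_n$, with $\phi(o_\pm)$ chosen so that $\Delta\phi(1)=\Delta\phi(n-1)=0$. Then $\|\Delta\phi\|_\infty\le C/n^2$. If $\theta=1$, then $|\phi(o_\pm)|\le C/n$ by \eqref{bc}. If $\theta<1$, then $\phi(o_\pm)=0$ for large $n$. In both cases $\phi-\phi_0$ has Lipschitz constant at most $C/n^2$. Using \eqref{rep}, \eqref{pairphi} at time $tn^2$, and $\bb E[J_{tn^2}]=z-y$, we obtain the second bound.

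(c) Consider the martingale $s\mapsto P_{t-s}G(\eta_{sn^2})$. Its bulk jumps have size at most $\|P_{t-s}G\|/n$ and total rate at most $Cn^3$. Its boundary jumps have size at most $\|P_{t-s}G\|L/n$ and rate at most $Cn^2/L$. So its predictable quadratic variation grows at rate at most $Cn\|P_{t-s}G\|^2$, and all its jumps are at most $\|G\|$. The two moment bounds follow from (a) and the Burkholder--Rosenthal inequality. Letting $t\to\infty$ in the first one gives the bound under $\mu_{ss}$. \qed

\section{Local equilibrium}\label{s8}

\subsection{Equilibrium states}
We prove Proposition \ref{prop:eq}, except for the assertions about $\Phi'$, which are proved in Section \ref{s9}.

\smallskip\noindent\emph{Ordering and uniqueness.}
The density is conserved by the dynamics. Conditioning on it, we write any element of $\mc M$ as a mixture of elements of $\mc M$ with almost surely constant density. Let $\pi,\pi'$ be two of these, with densities $r\le r'$. Run the basic coupling $(\eta_t,\xi_t)$ from $\pi\otimes\pi'$, and take a limit point of the time averaged laws. It is stationary and translation invariant, and its marginals are $\pi$ and $\pi'$.

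By (H2), a jump across a bond never increases the sum of $|\eta-\xi|$ over its two end points. Suppose that $\eta(x)>\xi(x)$ and $\eta(y)\le\xi(y)$, with $|x-y|=1$. The jumps $x\to y$ in $\eta$ alone and $y\to x$ in $\xi$ alone have total rate at least
\[
A(\eta(x))-A(\xi(x))+A(\xi(y))-A(\eta(y))\ge d_* .
\]
Each of these jumps moves a positive discrepancy from $x$ to $y$, where it annihilates a negative one if there is any.

Since $E|\eta(0)-\xi(0)|$ is constant in the stationary coupling, adjacent discrepancies of opposite signs have probability zero. A null cylinder event cannot be entered at positive rate. By induction on the distance, opposite discrepancies therefore do not occur at all. So $\eta$ and $\xi$ are almost surely ordered, and comparing their densities gives $\eta\le\xi$.

This proves uniqueness. On the set of densities $r$ for which $\nu_r$ exists, it also shows that $\nu_r[g]$ is Lipschitz in $r$ for each local $g$, and that
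\[
\Phi(r')-\Phi(r)\ge d_*(r'-r)\qquad\text{for } r\le r' .
\]

\smallskip\noindent\emph{Ergodicity.}
Take $\pi=\pi'=\nu_r$. The quantity $E|\eta_t(0)-\xi_t(0)|$ is non-increasing, and by the above it tends to zero. Let $\bar g$ be the spatial average of a local function $g$. By finite speed of propagation, conditionally on $\eta_0$ the averages of $g(\tau_x\eta_t)$ over long intervals have vanishing variance. So $\bar g(\eta_t)$ is almost surely a function of $\eta_0$, and likewise $\bar g(\xi_t)$ is a function of $\xi_0$. These two variables are thus independent, each has the law of $\bar g$ under $\nu_r$, and
\[
E|\bar g(\eta_t)-\bar g(\xi_t)|\le C\,E|\eta_t(0)-\xi_t(0)|\to0 .
\]
Hence $\bar g$ is $\nu_r$-almost surely constant.

\smallskip\noindent\emph{Existence.}
Let $\kappa(x,y)$ be symmetric, and let $Q(\eta)=\sum_{x,y}\kappa(x,y)\eta(x)\eta(y)$. On a ring, or on $\Sigma_n$ when $\kappa$ vanishes near the boundary, (H3) shows that the generator applied to $Q$ equals
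\begin{equation}\label{quad}
\begin{split}
&2\sum_{x,y}A(\eta(x))\,\eta(y)\,\Delta_x\kappa(x,y)\\
&\qquad+\sum_xa_x(\eta)\big[\kappa(x,x)+\kappa(x+1,x+1)-2\kappa(x,x+1)\big].
\end{split}
\end{equation}
Here $a_x$ is the total jump rate across $\{x,x+1\}$, which is bounded. Let $p_m$ be the uniform probability on $\{-m,\dots,m\}$.

Let $\pi_{n,k}$ be the stationary measure of the bulk dynamics on the ring $\bb Z/n\bb Z$ with $k$ particles. It is unique by (H1), and hence translation invariant. In \eqref{quad} take $\kappa(x,y)=q(x-y)$, where $q$ is even and $\Delta q=p_m-1/n$. The bracket equals $-\Delta q(0)=O(1/m)$, so
\[
\pi_{n,k}\Big[A(\eta(0))\Big(\sum_zp_m(z)\eta(z)-\frac kn\Big)\Big]=O(1/m).
\]
Let $n\to\infty$ with $k/n\to r$. Any local limit point of $\pi_{n,k}$ belongs to $\mc M$, so it is a mixture $\int\nu_v\,\lambda(dv)$, and $\lambda$ has mean $r$. Letting $m\to\infty$, we get $\mathrm{Cov}_\lambda(v,\Phi(v))=0$. Since $\Phi$ is strictly increasing, $\lambda=\delta_r$. Thus $\nu_r$ exists for every $r$, and
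\begin{equation}\label{ring}
\pi_{n,k}\to\nu_r\qquad\text{whenever }k/n\to r .
\end{equation}

\subsection{Proofs of Theorem \ref{thm:hydro} and Proposition \ref{prop:loc}}

\emph{Uniqueness.}
Let $e_k\in\mc C$ be the orthonormal eigenfunctions of $-\p_u^2$ with the conditions \eqref{bc}, and let $\lambda_k>0$ be the eigenvalues. If $\rho$ and $\tilde\rho$ are weak solutions with the same initial datum, \eqref{weak} gives
\[
\sum_k\lambda_k^{-1}\Big(\int(\rho_t-\tilde\rho_t)e_k\Big)^2=-2\int_0^t\!\!\int_0^1(\rho-\tilde\rho)\big(\Phi(\rho)-\Phi(\tilde\rho)\big)\,du\,ds\le0 .
\]
So $\rho=\tilde\rho$.

\smallskip\noindent\emph{Limit points.}
It suffices to treat deterministic initial configurations. For $f\in C_c^\infty(0,1)$, the functions $s\mapsto n^{-1}\bb E[G_f(\eta_{sn^2})]$ are uniformly Lipschitz. Along a subsequence, the mean profiles therefore converge weakly, for every $s$, to profiles $\rho_s$ that are weakly continuous in $s$. By Proposition \ref{prop:lip}(c), $\eta_{sn^2}\to\rho_s$ in probability.

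Along a further subsequence, the measures in Proposition \ref{prop:loc}(a) converge to some $ds\,du\,\pi_{s,u}(d\eta)$. Shifting $x$ by one site, or the microscopic time by a fixed amount, does not change this limit. By finite speed of propagation, $\pi_{s,u}\in\mc M$ for almost every $(s,u)$. So $\pi_{s,u}=\int\nu_v\,\lambda_{s,u}(dv)$, where $\lambda_{s,u}$ has mean $\rho(s,u)$.

Fix $\psi\in C_c^\infty(0,1)$, $\eps>0$ and $m\ge1$, and put $M=\lfloor\eps n\rfloor$. Let $q$ be the even function supported in $[-M,M]$ with $\Delta q=p_m-p_M$. Its increments are bounded by $1$, and $|q|\le M$. In \eqref{quad} take
\[
\kappa(x,y)=\psi(\tfrac xn)\psi(\tfrac yn)q(x-y).
\]
Then $|Q|\le C\eps^2n^3$, the bracket in \eqref{quad} is $O(1/m+1/n)$, and
\[
\Delta_x\kappa(x,y)=\psi(\tfrac xn)\psi(\tfrac yn)(p_m-p_M)(x-y)+O(1/n)\,\one\{|x-y|\le M+1\}.
\]
Dynkin's formula on $[0,Tn^2]$ gives
\[
\int_0^T\frac1n\sum_{x,y}\psi(\tfrac xn)\psi(\tfrac yn)(p_m-p_M)(x-y)\,\bb E\big[A(\eta_{sn^2}(x))\eta_{sn^2}(y)\big]ds=O\Big(\eps+\frac1m\Big)+o(1).
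\]
The sum over $y$ against $p_M$ is a macroscopic average of $\eta_{sn^2}$. It converges in probability, uniformly in $x$, to the corresponding average of $\psi\rho_s$. Letting $n\to\infty$, and then $m\to\infty$ and $\eps\to0$, we get
\[
\int_0^T\!\!\int_0^1\psi(u)^2\,\mathrm{Cov}_{\lambda_{s,u}}(v,\Phi(v))\,du\,ds=0 .
\]
Hence $\pi_{s,u}=\nu_{\rho(s,u)}$ almost everywhere.

\smallskip\noindent\emph{The equation.}
Given $\phi\in\mc C$, extend $\phi(\cdot/n)$ to $o_\pm$ so that $\Delta$ vanishes at $1$ and $n-1$. By \eqref{bc}, the two new values are $o(1)$. Subtracting the affine function with these values at $o_\pm$, we obtain $\phi_n:\bar\Sigma_n\to\bb R$ such that
\begin{equation}\label{phin}
\begin{gathered}
\phi_n(o_\pm)=0,\qquad\Delta\phi_n(1)=\Delta\phi_n(n-1)=0,\\
\phi_n(x)=\phi(\tfrac xn)+o(1),\qquad n^2\Delta\phi_n(x)=\phi''(\tfrac xn)+o(1).
\end{gathered}
\end{equation}
The last two estimates are uniform over $x\in\Sigma_n$ and over $2\le x\le n-2$, respectively. In particular,
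\[
\frac{n\phi_n(1)}L=n\big(\phi_n(2)-\phi_n(1)\big)\to\phi'(0),\qquad\frac{n\phi_n(n-1)}L\to-\phi'(1).
\]
By (H3),
\[
\mc L_n\sum_x\phi_n(x)\eta(x)=\sum_xA(\eta(x))\Delta\phi_n(x)+\frac{\alpha\phi_n(1)+\beta\phi_n(n-1)}L .
\]
Passing to the limit in Dynkin's formula gives \eqref{weak}. By uniqueness, the whole sequence converges. This proves the hydrodynamic limit and Proposition \ref{prop:loc}(a).

\smallskip\noindent\emph{Part (b).}
We may assume that $\psi$ has compact support. We may then replace $g$ by its average $g_m$ over $m$ consecutive shifts, at a cost $o(1)$. For continuous $w(s,u)$, part (a) and the ergodicity of $\nu_r$ give
\[
\lim_{m\to\infty}\lim_{n\to\infty}\bb E\int_0^T\frac1n\sum_x\big|g_m(\tau_x\eta_{sn^2})-w(s,\tfrac xn)\big|\,ds=\int_0^T\!\!\int_0^1\big|\nu_{\rho(s,u)}[g]-w\big|\,du\,ds .
\]
The right side can be made arbitrarily small by the choice of $w$, which proves (b).

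\smallskip\noindent\emph{Part (c).}
Let $\theta=1$ and $\phi(u)=((\eps-u)^+)^2/(2\eps)$. Then $n^{-1}G_\phi=O(\eps^2)$, its Dynkin martingale has variance $O(1/n)$, and
\[
n\mc L_nG_\phi=\frac1{\eps n}\sum_{x\le\eps n}A(\eta(x))-A(\eta(1))+O(\eps)+o(1).
\]
Multiply by $\psi\in C^1[0,T]$, integrate by parts in time and use (b). We get
\[
\limsup_{n\to\infty}\bb E\Big|\int_0^T\psi(s)\Big(A(\eta_{sn^2}(1))-\frac1\eps\int_0^\eps\Phi(\rho(s,u))\,du\Big)ds\Big|\le C_\psi\,\eps .
\]
So the averages over $[0,\eps]$, tested against $\psi$, form a Cauchy family as $\eps\to0$. As they take values in $[0,1]$, the limit $m_0$ exists, and (c) follows by density. The right end point is treated in the same way. \qed

\section{The linear response}\label{s9}

\subsection{The environment seen from a second class particle}
On $\bb Z$, the process $\xi_t=\tau_{X_t}\zeta_t$ is a Feller process on the compact set $\{\xi:\xi(0)<K\}$. We call it the \emph{environment process}. Let
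\[
E_0=\{\xi(1)=0\},\qquad E_K=\{\xi(1)=K\}.
\]
We say that a stationary law $\mc Q$ of the environment process is \emph{$r$-admissible} if the following two measures are absolutely continuous with respect to $\nu_r$:
\begin{itemize}
\item the restriction of $\mc Q$ to $E_0$;
\item the image under $\xi\mapsto\xi+\delta_0$ of the restriction of $\mc Q$ to $E_K$.
\end{itemize}

\begin{lemma}\label{lem:env}
For each $r\in[0,K]$ there is a number $\tilde D(r)$ such that $\mc Q[d(\xi(0))]=\tilde D(r)$ for every $r$-admissible $\mc Q$.
\end{lemma}

\begin{proof}
Define
\[
\Lambda(\xi)=\limsup_{k\to\infty}\frac1k\int_0^k\bb E_\xi[d(\xi_t(0))]\,dt .
\]
If $\mc Q$ is stationary, the ergodic theorem shows that $\mc Q[\Lambda]=\mc Q[d(\xi(0))]$, and that $\Lambda(\xi_1)=\Lambda(\xi_0)$ almost surely for the stationary process. It is therefore enough to show that $\Lambda$ is $\mc Q$-almost surely equal to a number depending only on $r$.

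Two second class particles over the same $\zeta$ meet almost surely, because their distance is a non-negative martingale that makes unit jumps at rate at least $d_*$ until it vanishes. Hence $\Lambda(\tau_y\zeta)$ is the same for all free sites $y$ of $\zeta$. For $r<K$, the ergodicity of $\nu_r$ implies that this common value is $\nu_r$-almost surely a constant $\tilde D(r)$.

Let $B=\{\xi:\sum_{x\ge1}(K-\xi(x))<\infty\}$, a set which the environment process does not leave. By (H1), finitely many jumps among the sites $x\ge1$ lead from any $\xi\in B$ to $E_K$, and from any $\xi\notin B$ to $E_0$. In each case, the process is in that set at time $1$ with positive probability.

Suppose that $r<K$. Then $\nu_r(B)=0$, so $\mc Q(B\cap E_K)=0$ by admissibility, and $\mc Q(B)=0$ by stationarity. Also by admissibility, $\Lambda=\tilde D(r)$ holds $\mc Q$-almost surely on $E_0$. Since $\mc Q$-almost every configuration can reach $E_0$ and $\Lambda(\xi_1)=\Lambda(\xi_0)$, this equality holds $\mc Q$-almost surely.

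Suppose that $r=K$. Then $\mc Q(E_0)=0$, so $\mc Q(B)=1$ by stationarity. On $E_K$, the measure $\mc Q$ charges only the configuration with a single hole at the origin. That configuration is absorbing for the environment process, and there $\Lambda=d(K-1)$. The same argument now gives the claim with $\tilde D(K)=d(K-1)$.
\end{proof}

Admissibility will come from the next estimate, which requires no information on the law of $\zeta$. In its statement $(\zeta,X)$ stands for $(\zeta_{sn^2},X_{sn^2})$, and the initial state is arbitrary.

\begin{lemma}\label{lem:kry}
We have
\begin{equation}\label{k0}
\int_0^T\frac1n\sum_{x\in\Sigma_n}\big(n\,\bb P(X=x)\big)^2\,ds\le C .
\end{equation}
For every continuous $\Psi\ge0$ on $[0,T]\times[0,1]\times\{0,\dots,K\}^{\bb Z}$,
\begin{equation}\label{k1}
\begin{split}
&\bb E\int_0^T\Psi(s,\tfrac Xn,\tau_X\zeta)\,\one\{1\le X\le n-2,\ \zeta(X+1)=0\}\,ds\\
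&\qquad\le C\Big(\bb E\int_0^T\frac1n\sum_{x\in\Sigma_n}\Psi(s,\tfrac xn,\tau_x\zeta)^2\,ds\Big)^{1/2},
\end{split}
\end{equation}
with $C$ independent of $\Psi$. The same bound holds with the condition $\zeta(X+1)=K$ in the indicator, if $\zeta+\delta_X$ replaces $\zeta$ in the argument of $\Psi$ on both sides.
\end{lemma}

\begin{proof}
Let $\tilde X$ be a copy of $X$ with the same starting point, independent of $X$ given the trajectory of $\zeta$. We do not keep the two together when they meet. Since $X-\tilde X$ is a martingale, $|X-\tilde X|$ has non-negative drift.

Suppose that $X=\tilde X=x\le n-2$ and $\zeta(x+1)=0$, and let $a=\zeta(x)$. By rule (i), each particle jumps alone to $x+1$ at rate $b(a+1,0)-b(a,0)=d(a)$. In this situation the drift is at least $2d_*$. Since $|X-\tilde X|\le3n$, the expected microscopic time spent in it is at most $Cn$.

Let $w_s(x)$ be the conditional probability of $\{X_{sn^2}=x\}$ given the trajectory of $\zeta$. We have shown that
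\[
\bb E\int_0^T\sum_{x=1}^{n-2}w_s(x)^2\,\one\{\zeta_{sn^2}(x+1)=0\}\,ds\le\frac Cn .
\]
The Cauchy--Schwarz inequality gives \eqref{k1}.

For the last assertion, exchange particles and holes. The pair $(K-\zeta-\delta_X,X)$ is a process with a second class particle for the rates $b(K-c,K-a)$, the function $1-A(K-a)$ and the reservoir parameters $1-\alpha$, $1-\beta$. These satisfy (H1)--(H3), so \eqref{k1} applies to them.

For \eqref{k0}, repeat the argument with two completely independent copies of $(\zeta,X)$. The two particles then separate at rate at least $d_*$ whenever they occupy the same site of $\Sigma_n$.
\end{proof}

\subsection{The diffusion coefficient}
We now complete the proof of Proposition \ref{prop:eq}. Run $(\zeta,X)$ on the ring $\bb Z/n\bb Z$, with $k<Kn$ particles in $\zeta$. Let $\mc Q_{n,k}$ be the long time average of the law of $\tau_X\zeta$, and let $\Phi_n(k)=\pi_{n,k}[A(\eta(0))]$. Since
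\[
d(\zeta(X))=\sum_x\big\{A((\zeta+\delta_X)(x))-A(\zeta(x))\big\},
\]
we have
\begin{equation}\label{incr}
\mc Q_{n,k}[d(\xi(0))]=n\big(\Phi_n(k+1)-\Phi_n(k)\big).
\end{equation}

Repeat the proof of Lemma \ref{lem:kry} with $j(n-j)$ in place of $|X-\tilde X|$, where $j\in\{0,\dots,n-1\}$ is $X-\tilde X$ modulo $n$. The drift of this bounded quantity is always at least $-C$. It is at least $2d_*(n-1)$ when $X=\tilde X$ and $\zeta(X+1)=0$. So the long run fraction of time spent in the latter situation is at most $C/n$. Hence, for local $g\ge0$,
\[
\mc Q_{n,k}[g\,\one_{E_0}]\le C\,\pi_{n,k}[g^2]^{1/2},\qquad\mc Q_{n,k}[g(\xi+\delta_0)\one_{E_K}]\le C\,\pi_{n,k+1}[g^2]^{1/2},
\]
the second bound following by exchanging particles and holes.

Let $k/n\to r$. Every local limit point of $\mc Q_{n,k}$ is stationary for the environment process on $\bb Z$. By \eqref{ring} and the two bounds above, it is $r$-admissible. By Lemma \ref{lem:env}, the quantity \eqref{incr} converges to $\tilde D(r)$. Since this holds for every $r$ and every sequence with $k/n\to r$, the function $\tilde D$ is continuous and the convergence is uniform. Summing over $k$ and using \eqref{ring}, we obtain $\Phi(r)=\int_0^r\tilde D(v)\,dv$. Thus $\Phi\in C^1$, and $D=\tilde D$ takes values in $[d_*,1]$. \qed

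\subsection{Proof of Proposition \ref{prop:resp}(a)}
Start $(\zeta,X)$ from $(\zeta^n,y_n)$ at macroscopic time $s$. For $v\in[s,t]$, write $(\zeta^v,X^v)$ for its state at macroscopic time $v$. Then
\[
R^n_s(y_n,\zeta^n)=\bb E\big[f(X^t/n)\,\one\{X^t\in\Sigma_n\}\big].
\]
By uniqueness for \eqref{hydro}, Proposition \ref{prop:loc} applies on $[s,t]$ to both $\zeta$ and $\zeta+\delta_X$, with the same solution $\rho$.

Consider the occupation measures
\[
dv\;\bb P\big(X^v\in\Sigma_n,\ X^v/n\in du,\ \tau_{X^v}\zeta^v\in d\xi\big).
\]
Given any subsequence, choose a further one along which they converge weakly. By \eqref{k0}, the limit has the form $p(v,u)\,dv\,du\,\mc Q_{v,u}(d\xi)$ with $\|p\|_{L^2}\le C$, and the sites $1$ and $n-1$ carry vanishing mass.

A shift of the microscopic time by a fixed amount does not change the limit. Over such a time $X$ moves by $O(1)$ sites. Moreover, away from the boundary, the law of the environment evolves as on $\bb Z$, up to an error that vanishes uniformly in the configuration. By the Feller property, $\mc Q_{v,u}$ is therefore stationary for the environment process, for almost every $(v,u)$ with $p(v,u)>0$.

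Now pass to the limit in \eqref{k1}, using Proposition \ref{prop:loc}(a). The restriction of the limit measure to $E_0$ has a square integrable density with respect to $dv\,du\,\nu_{\rho(v,u)}(d\xi)$. The last assertion of Lemma \ref{lem:kry} gives the corresponding statement on $E_K$. So $\mc Q_{v,u}$ is $\rho(v,u)$-admissible for almost every such $(v,u)$, and
\begin{equation}\label{homog}
\mc Q_{v,u}[d(\xi(0))]=D(\rho(v,u)).
\end{equation}

Let $\phi$ be a smooth element of $\bb W$, and construct $\phi_n(v,\cdot)$ from $\phi(v,\cdot)$ as in \eqref{phin}. Apply the time dependent form of \eqref{dyn} to $\phi_n$. By \eqref{homog},
\[
\bb E[\phi_n(t,X^t)]-\phi_n(s,y_n)\longrightarrow\int_s^t\!\!\int_0^1p\,\big(\p_v\phi+D(\rho)\p_u^2\phi\big).
\]
Consequently, along the chosen subsequence,
\[
\limsup_n\big|R^n_s(y_n,\zeta^n)-\phi(s,u)\big|\le\|\phi(t,\cdot)-f\|_\infty+C\big\|\p_v\phi+D(\rho)\p_u^2\phi\big\|_{L^2}.
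\]
Let $\phi$ converge in $\bb W$ to the solution $U$ of \eqref{back}. Then it also converges uniformly, and the right side tends to zero. This proves that $R^n_s(y_n,\zeta^n)\to U(s,u)$.

The Lipschitz bound on $U(s,\cdot)$ follows from \eqref{Rlip}, since any two sites can be made free without changing the limit of $\zeta^n$. \qed

\subsection{Proof of Proposition \ref{prop:resp}(b)}
Fix $\delta\in(0,t-s)$. Start the pair $X^-,X^+$ from $y_n$ and $y_n+1$, over $\zeta^n$. In this proof $\zeta$ and $X^\pm$ are evaluated at time $\delta n^2$. By \eqref{rep},
\begin{equation}\label{step}
R^n_s(y_n+1,\zeta^n)-R^n_s(y_n,\zeta^n)=\bb E\big[R^n_{s+\delta}(X^+,\zeta)-R^n_{s+\delta}(X^-,\zeta)\big].
\end{equation}
Define $U_n$ on the real interval $[o_-,o_+]$ as follows. It equals $U(s+\delta,\cdot/n)$ on $[1,n-1]$, it vanishes at $o_\pm$, and it is affine on the two remaining segments. By part (a) and \eqref{bc}, $|U_n'|\le C/n$.

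\smallskip\noindent\emph{Step 1: replacing the response by $U_n$.}
Fix $\eps>0$. By part (a), there is a weak neighborhood $\mc N$ of $\rho_{s+\delta}$ with the following property. For large $n$, for every configuration $\zeta'$ whose empirical profile lies in $\mc N$, and for every free point $x$,
\[
|R^n_{s+\delta}(x,\zeta')-U_n(x)|\le\eps .
\]
We may take $\mc N$ to be defined by finitely many test functions in $C_c^\infty(0,1)$. By Theorem \ref{thm:hydro} and the fourth moment bound of Proposition \ref{prop:lip}(c), the profile of $\zeta$ lies outside $\mc N$ with probability $O(n^{-2})$.

The integrand in \eqref{step} vanishes on $\{\varsigma\le\delta n^2\}$, and so does $U_n(X^+)-U_n(X^-)$. By Lemma \ref{lem:pair}, replacing $R^n_{s+\delta}$ by $U_n$ changes $n$ times \eqref{step} by at most
\[
2\eps n\,\bb P(\varsigma>\delta n^2)+O(1/n)\le C\eps/\sqrt\delta+O(1/n).
\]
As $\eps$ is arbitrary, this error tends to zero for fixed $\delta$.

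\smallskip\noindent\emph{Step 2: localization.}
Let $V=\p_uU(s,u)$. Since $\bb E[X^+-X^-]=1$,
\begin{equation}\label{loc}
n\,\bb E\big[U_n(X^+)-U_n(X^-)\big]-V=\bb E\int_{X^-}^{X^+}\big(nU_n'(z)-V\big)\,dz .
\end{equation}
Choose $\gamma>0$ with $[u-\gamma,u+\gamma]\subset(0,1)$. For $|z/n-u|\le\gamma$, the integrand is bounded by
\[
\omega(\gamma,\delta)=\sup_{|u'-u|\le\gamma}\big|\p_uU(s+\delta,u')-V\big| .
\]
Elsewhere it is bounded by $C$.

Take a smooth $\phi_0:\bb R\to\bb R$ such that $0\le\phi_0'\le1$, $\phi_0'=0$ near $u$, and $\phi_0'=1$ outside $[u-\gamma,u+\gamma]$. Put $\phi(z)=n\phi_0(z/n)$. For large $n$, this function is affine near both ends of $[o_-,o_+]$, so $\|\Delta\phi\|_\infty\le C_\gamma/n$. Also $\phi(y_n+1)=\phi(y_n)$. By \eqref{pairphi},
\[
\bb E\int_{X^-}^{X^+}\one\{|z/n-u|>\gamma\}\,dz\le\bb E\big[\phi(X^+)-\phi(X^-)\big]\le C_\gamma\sqrt\delta .
\]
So \eqref{loc} is bounded in absolute value by $\omega(\gamma,\delta)+C_\gamma\sqrt\delta$. Combining the two steps,
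\[
\limsup_{n\to\infty}\Big|n\big[R^n_s(y_n+1,\zeta^n)-R^n_s(y_n,\zeta^n)\big]-V\Big|\le\omega(\gamma,\delta)+C_\gamma\sqrt\delta .
\]
By Proposition \ref{prop:back}, $\p_uU$ is continuous at $(s,u)$. Letting $\delta\to0$ and then $\gamma\to0$ finishes the proof. \qed

\end{document}
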